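\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[An analytic counterexample to the Deift conjecture]{Thin spectra in the continuum and an analytic counterexample to the Deift conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct real-analytic quasi-periodic potentials on the line whose spectrum consists of a half-line and an exact analytic image of the spectrum of the critical almost Mathieu operator. For any Diophantine frequency, this yields initial data for the KdV equation whose solution is global, bounded, analytic and quasi-periodic in space, but not almost periodic in time. Thus the Deift conjecture fails in the analytic class. Together with a dimension bound of Helffer, Liu, Qu and Zhou, it also yields analytic quasi-periodic Schr\"odinger operators on $\R^d$ whose spectrum is a Cantor set of arbitrarily small dimension followed by a half-line.
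\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the operator $H_u=-\frac{d^2}{dx^2}+u$ on $L^2(\R)$ and the Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t-6uu_x+u_{xxx}=0,
\end{equation}
for functions $u$ that are real-analytic and quasi-periodic in $x$. We ask how thin a part of the spectrum $\Sp(H_u)$ can be, and what thinness implies for \eqref{kdv}. Throughout, $\T=\R/\Z$, and $\alpha$ is an irrational number with
\[
\beta(\alpha):=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}=0,
\]
where the $q_n$ are the denominators of its convergents. Every Diophantine number has this property.

\subsection{The Deift conjecture}

Smooth periodic initial data give solutions of \eqref{kdv} that are almost periodic in time \cite{MT}. Deift \cite{D1,D2} conjectured the same for almost periodic initial data. The conjecture was confirmed for a class of limit-periodic data by Egorova \cite{Eg}. Binder, Damanik, Goldstein and Lukic \cite{BDGL} proved it for small analytic quasi-periodic data with Diophantine frequency; see also \cite{EVY}. In all these results the spectrum is thick and absolutely continuous.

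In the other direction, Damanik, Luki\'c, Volberg and Yuditskii \cite{DLVY} outlined a program for a counterexample, based on spectra for which the direct Cauchy theorem fails. Chapouto, Killip and Vi\c san \cite{CKV} then found an almost periodic initial datum whose solution is no longer almost periodic in $x$ at a later time. Their example has low regularity, and this is essential to its mechanism. To our knowledge the conjecture has remained open for smooth data, and in particular for large analytic quasi-periodic data. We show that it is false there.

\begin{thm}\label{main}
Let $\beta(\alpha)=0$. For all sufficiently large $T$ outside a countable set, there is a real-analytic function $U:\T^2\times\R\to\R$ such that, for every $\theta\in\T$, the function
\begin{equation}\label{hull}
u_\theta(x,t)=U\Big(\frac xT,\ \theta-\frac{\alpha x}T,\ t\Big)
\end{equation}
has the following properties.

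(1) It solves \eqref{kdv} on $\R^2$, and it is bounded together with each of its derivatives.

(2) The set of $x$ for which $t\mapsto u_\theta(x,t)$ is Bohr almost periodic has no accumulation point in $\R$.
\end{thm}

\begin{rem}
(1) Bounded solutions of \eqref{kdv} are determined by their initial data \cite{CKV}. So no other bounded solution with the same data can restore the conjecture.

(2) Statement (2) rules out almost periodicity of $t\mapsto u_\theta(\cdot,t)$ in the uniform topology, and also in the locally uniform topology. In contrast with \cite{CKV}, analyticity and quasi-periodicity in $x$ persist for all time.

(3) One may take for $\alpha$ the golden mean. Hence the smallness assumption in \cite{BDGL} cannot be removed.
\end{rem}

\subsection{A Cantor set below a half-line}

For quasi-periodic Schr\"odinger operators on $\R^d$, $d\ge2$, the spectrum is expected to contain a half-line. Karpeshina, Parnovski and Shterenberg \cite{KPS} proved this for trigonometric polynomials and almost all frequencies. Much less is known at low energies. Damanik, Fillman and Gorodetski constructed limit-periodic potentials whose whole spectrum is a Cantor set \cite{DFG1}. They also gave the first examples in which a Cantor part and a half-line coexist \cite{DFG2}. Those examples are generated by the Fibonacci substitution and are not almost periodic.

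On $\Z^d$, Cantor spectrum was obtained by Helffer, Liu, Qu and Zhou \cite{HLQZ} for sums of critical almost Mathieu operators, and recently in \cite{KaPS} for discontinuous monotone potentials. We carry the mechanism of \cite{HLQZ} to the continuum. This gives, as far as we know, the first example of coexistence with an analytic quasi-periodic potential.

\begin{thm}\label{main-2}
Let $d\ge1$ and $\delta\in(0,1)$. For $\alpha$ in a dense set of positive Hausdorff dimension, and for all sufficiently large $T$, there is a real-analytic $U_0:\T^2\to\R$ such that
\[
\Sp\Big(-\Delta+\sum_{j=1}^dU_0\big(x_j/T,-\alpha x_j/T\big)\Big)=\mathcal C\cup[E_*,\infty)
\]
on $L^2(\R^d)$. Here $\mathcal C\subset(-\infty,E_*)$ is a Cantor set with $0<\dim_H\mathcal C\le\overline{\dim}_B\,\mathcal C\le\delta$.
\end{thm}

\subsection{Exact copies of discrete spectra}

For real-analytic $v:\T\to\R$, consider on $\ell^2(\Z)$ the operator
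\[
(J_\theta\psi)_n=\psi_{n+1}+\psi_{n-1}+v(\theta+n\alpha)\psi_n .
\]
Let $\nu$ be its density of states measure and $\Sigma=\operatorname{supp}\nu$ its spectrum. The critical almost Mathieu operator is the case $v(\theta)=2\cos2\pi\theta$. Both theorems above rest on the following one.

\begin{thm}\label{main-3}
Let $v$ be real-analytic and $\beta(\alpha)=0$. For all sufficiently large $T$ there are a real-analytic function $U:\T^2\times\R\to\R$ and a positive real-analytic function $\phi$ on a neighborhood of the convex hull of $\Sigma$ with the following properties.

(1) We have $\phi'>0$ and $\phi=1+O(e^{-T})$.

(2) Each function \eqref{hull} solves \eqref{kdv} and is bounded together with each of its derivatives.

(3) For all $\theta$ and $t$,
\[
\Sp\big(H_{u_\theta(\cdot,t)}\big)=\Sigma^T\cup[0,\infty),\qquad \Sigma^T:=\{-\phi(z)^2:z\in\Sigma\}.
\]
\end{thm}

Earlier links between discrete and continuum models include an exact reduction for $\delta$-potentials, with an energy-dependent coupling \cite{BFLT}, asymptotic reductions in the adiabatic limit \cite{FK}, and the embedding of a single cocycle close to a constant \cite{YZ}. Theorem \ref{main-3} is exact at all energies at once.

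\subsection{Ideas of the proof}

The idea we take from \cite{HLQZ} is to use the thin spectrum of the critical almost Mathieu operator as a building block. Small upper box dimension survives Lipschitz maps and Minkowski sums, so a copy of this spectrum can be used in any dimension. The copy has to be exact, because an arbitrarily small change of the coupling gives the spectrum positive measure.

\subsubsection{The construction}
We attach a soliton to each eigenvalue $z_i$ of a large truncation of $J_\theta$, with parameter $k_i=\phi(z_i)$. The soliton tau function is a sum over sets of eigenvalues, weighted by squared Cauchy determinants. The overlaps of fermionic half-line states with the eigenvectors of $J_\theta$ give squared Vandermonde determinants. The ratio of the two weights is the exponential of a small analytic pair interaction. We choose $\phi$ so that the mean field of this interaction is exactly a translation by $T$. The infinite-volume limit is then quasi-periodic.

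Limits of multisolitons go back to \cite{Lu,Ma,GKZ}, and Kotani \cite{Ko} studied the KdV flow and ergodic potentials in this class. Expressing the fluctuations of an orthogonal polynomial ensemble through its Jacobi matrix is an idea of Breuer and Duits \cite{BD}.

\subsubsection{Failure of almost periodicity}
Suppose the solution were almost periodic in time. In each gap, the Weyl solution at $x=0$ would rotate with some mean frequency. We determine these frequencies by potential theory and show that they are rationally independent for all but countably many $T$. We can then push the Dirichlet eigenvalues to the right ends of all the gaps simultaneously. Since the gaps have full measure, the diagonal Green function continues analytically across the Cantor set, which is impossible.

Using independent frequencies to reach a forbidden point of the isospectral set is in the spirit of \cite{DLVY}. Our equation for the frequencies is a form of the dispersion relation for a soliton gas \cite{El}. Theorem \ref{main} uses only that $\Sigma$ has measure zero and that the Lyapunov exponent vanishes on it. Theorem \ref{main-2} needs the dimension bound of \cite{HLQZ}.

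\subsection{Outline of the paper}

Section \ref{s2} deduces Theorem \ref{main-2} from Theorem \ref{main-3}. Section \ref{s3} collects facts about soliton potentials. Theorem \ref{main-3} is proved in Section \ref{s4}. Section \ref{s5} studies the time frequencies, and Section \ref{s6} proves Theorem \ref{main}.

\section{Proof of Theorem \ref{main-2}}\label{s2}

We use the following result.

\begin{thm}[{\cite[Theorem 1.3]{HLQZ}}]\label{hlqz}
Let $v=2\cos2\pi\theta$ and $\delta'\in(0,1)$. There is a dense set of irrational $\alpha$, of positive Hausdorff dimension, for which $\beta(\alpha)=0$ and $0<\dim_H\Sigma\le\overline{\dim}_B\Sigma\le\delta'$.
\end{thm}

\noindent{\bf Proof of Theorem \ref{main-2}.}
Take $\alpha$ from Theorem \ref{hlqz} with $\delta'=\delta/d$. Apply Theorem \ref{main-3} and put $U_0=U(\cdot,\cdot,0)$. The potential is separable, so the spectrum is the sum of $d$ copies of $\Sigma^T\cup[0,\infty)$. This sum equals $\mathcal C\cup[E_*,\infty)$, where
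\[
\mathcal C=\Sigma^T+\dots+\Sigma^T\quad(d\text{ terms}),\qquad E_*=(d-1)\min\Sigma^T .
\]
Since $\Sigma^T$ lies within $O(e^{-T})$ of $-1$, we have $\max\mathcal C<E_*$ for large $T$.

The set $\Sigma^T$ is a bi-Lipschitz image of $\Sigma$, and $\mathcal C$ is a Lipschitz image of $(\Sigma^T)^d$. By the product formula for upper box dimension \cite{Fal}, $\overline{\dim}_B\,\mathcal C\le d\delta'=\delta$. Also $\mathcal C$ contains a translate of $\Sigma^T$, so $\dim_H\mathcal C>0$. Finally, $\Sigma$ has no isolated points, so neither does $\mathcal C$. Hence $\mathcal C$ is a Cantor set.
\hfill$\Box$

\section{Soliton potentials and their basic properties}\label{s3}

For bounded $u$ and $E\notin\Sp(H_u)$, let $\psi_\pm$ be the solutions of $H_u\psi=E\psi$ that are square integrable at $\pm\infty$. Put $m_\pm(E)=\pm\psi_\pm'(0)/\psi_\pm(0)$. These are Herglotz functions, and so is the diagonal Green function $G=-1/(m_++m_-)$ at $x=0$. We write $E=-k^2$ with $\Re k>0$.

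\subsection{Three known results}

\begin{lem}[\cite{GGKM}]\label{sol}
Given finitely many distinct $k_i>0$ and numbers $\rho_i>0$, let
\begin{equation}\label{tau}
\tau(x,t)=\sum_A\ \prod_{i\in A}\rho_ie^{-2k_ix+8k_i^3t}\prod_{\substack{i,j\in A\\ i<j}}\Big(\frac{k_i-k_j}{k_i+k_j}\Big)^2,
\end{equation}
where $A$ runs over all sets of indices. Then $u=-2\partial_x^2\log\tau$ solves \eqref{kdv}. Let $\tau^{(k)}$ be obtained by replacing each $\rho_i$ with $\rho_i\frac{k-k_i}{k+k_i}$. Then $\psi=e^{-kx}\tau^{(k)}/\tau$ solves $H_u\psi=-k^2\psi$.
\end{lem}

Let $\mathcal R$ be the closure, under locally uniform convergence, of the set of these potentials $u(\cdot,t)$ with all $k_i\le2$.

\begin{lem}[\cite{Lu,Ma}; see also \cite{Ko,HMR}]\label{mar}
The elements of $\mathcal R$ extend holomorphically to the strip $|\Im x|<1/4$ and are uniformly bounded there. For each $u\in\mathcal R$ there is a positive measure $\sigma$ on $[-2,2]$, of mass $-u(0)/2$, such that
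\[
m_+(-k^2)=-k+\int\frac{d\sigma(y)}{k-y}.
\]
\end{lem}

\begin{lem}[\cite{JM}]\label{jm}
Let $u$ be almost periodic. For $E$ nonreal or below the spectrum, $\psi_+'/\psi_+$ is almost periodic in $x$. Its mean value $-w$ is holomorphic in $E$, and $\Re w>0$. For real $E$, the number $-\frac1\pi\Im w(E+i0)$ is the integrated density of states. The spectrum is the set of points near which this function is not constant.
\end{lem}

\subsection{The Lax system}

Let $u$ be a smooth solution of \eqref{kdv} with $u(\cdot,t)\in\mathcal R$ for all $t$. The equations
\begin{equation}\label{lax}
\psi_{xx}=(u-E)\psi,\qquad \psi_t=(2u+4E)\psi_x-u_x\psi
\end{equation}
are compatible. For each $x$, the vector $\Psi=(\psi,\psi_x)$ solves a linear ordinary differential equation in $t$, with coefficients bounded uniformly in $(x,t)$. Hence
\begin{equation}\label{gron}
e^{-C|t|}|\Psi(x,0)|\le|\Psi(x,t)|\le e^{C|t|}|\Psi(x,0)|,\qquad C=C(E).
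\end{equation}
In particular, \eqref{lax} carries Weyl solutions to Weyl solutions. The spectrum is the closure of the set of real energies with a nonzero polynomially bounded solution \cite{Si}. So \eqref{gron} also shows that $\Sp(H_{u(\cdot,t)})$ does not depend on $t$.

The next lemma bounds growth in time by growth in space.

\begin{lem}\label{speed}
Suppose in addition that $u(\cdot,0)$ is almost periodic, and let $\gamma=\Re w$ be given by Lemma \ref{jm}. For every bounded set of nonreal energies there is a constant $V$ such that the solution of \eqref{lax} with $\psi(\cdot,0)=\psi_+$ satisfies
\[
\limsup_{|t|\to\infty}\frac{\log|\Psi(0,t)|}{|t|}\le V\gamma .
\]
\end{lem}

\begin{proof}
From \eqref{lax} we get $\psi_t=-4\psi_{xxx}+6u\psi_x+3u_x\psi$, and hence
\[
\partial_t|\psi|^2=\partial_xj,\qquad j=4|\psi_x|^2+(8\Re E-2u)|\psi|^2 .
\]
Let $\chi(x)=(1+e^{-cx})^{-1}$ with $c=2\gamma+1$. Then $c$ is bounded on our set of energies, $\chi'>0$, and $|\chi'''|\le c^2\chi'$. By Lemma \ref{jm}, for $0<\eta<\min(\gamma,1/2)$,
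\[
|\Psi(x,0)|\le C_\eta e^{-\gamma x+\eta|x|}.
\]
Together with \eqref{gron}, this justifies the integrations by parts below.

Since $\partial_x^2|\psi|^2=2|\psi_x|^2+2(u-\Re E)|\psi|^2$, there is a constant $V$ such that
\[
\int\chi'(x+y)|j|\,dx\le V\int\chi'(x+y)|\psi|^2dx\qquad\text{for all }y,t.
\]
Fix $t_1$. It follows that $\int\chi(x+V|t_1-t|)\,|\psi(x,t)|^2dx$ does not increase as $t$ moves from $0$ to $t_1$. Therefore
\[
\int\chi(x)|\psi(x,t_1)|^2dx\le\int\chi(x+V|t_1|)|\psi(x,0)|^2dx\le C_\eta'e^{2(\gamma+\eta)V|t_1|}.
\]
By the first equation in \eqref{lax}, the left side is at least a constant times $|\Psi(0,t_1)|^2$. Let $\eta\to0$.
\end{proof}

\section{A soliton gas built from a discrete operator}\label{s4}

In this section we prove Theorem \ref{main-3}. Choose $h>0$ such that $v$ is bounded and holomorphic on $|\Im\theta|<2h$. Let $R_0=2+\sup|v|$, the supremum being taken over that strip.

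A \emph{functional} is a sequence $\xi=(\xi_a)_{a\ge0}$. A compactly supported measure is identified with its sequence of moments. For power series $g=\sum g_az^a$ and $F=\sum F_{ab}z^az'^b$ we write
\[
\xi(g)=\sum g_a\xi_a,\qquad F(\xi,\xi')=\s\sum F_{ab}\xi_a\xi'_b,\qquad F(\xi,z)=F(\xi,\delta_z).
\]
All functionals below satisfy $|\xi_a|\le CR^a$ with $R$ independent of $T$. The radii of convergence of the power series tend to infinity with $T$, so these sums converge.

\subsection{The change of energy}

Let $W$ be the Lambert function, defined near $0$ by $We^W=y$. Its Taylor series is
\begin{equation}\label{lambert}
W(y)=\sum_{n\ge1}W_ny^n,\qquad W_n=\frac{(-n)^{n-1}}{n!}\ne0 .
\end{equation}
Fix $r>0$ so small that $|W|<1/4$ and $|W'-1|<1/4$ on $|y|\le r$. Let $\mathcal A$ be the Banach algebra of bounded holomorphic functions on $|y|<r$, and let $\mathcal A_0=\{Y\in\mathcal A:Y(0)=0\}$.

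For $|y'|\le r/2$, the map $Y\mapsto(Y-Y(y'))/(\cdot-y')$ has norm at most $4/r$ on $\mathcal A$. So for $Y$ near $W$ and small $\eps$, the function
\[
\widetilde F(y,y')=\log\frac{Y(y)-Y(y')}{y-y'}-\log\Big(1+\eps\,\frac{Y(y)+Y(y')}2\Big)
\]
is holomorphic and uniformly bounded on $|y|<r$, $|y'|<r/2$.

\begin{lem}\label{phi}
For $(s,\eps)$ near $(0,0)\in\C^2$ there is $Y\in\mathcal A_0$ such that
\begin{equation}\label{eqY}
Y(y)+\int\widetilde F(y,sz)\,d\nu(z)=0 .
\end{equation}
It depends holomorphically on $(s,\eps)$, equals $W$ at $(0,0)$, and has real coefficients for real $(s,\eps)$.
\end{lem}

\begin{proof}
The left side of \eqref{eqY} is a holomorphic $\mathcal A$-valued function of $(Y,s,\eps)$. At $(W,0,0)$ it equals $W+\log(W/y)=0$. Its derivative in $Y$ at that point is multiplication by $(1+W)/W$, which is an isomorphism from $\mathcal A_0$ onto $\mathcal A$. The implicit function theorem gives $Y$, and reality follows from uniqueness.
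\end{proof}

For large $T$ we now set
\[
\eps=1/T,\qquad s=2Te^{-T},\qquad \phi(z)=1+\eps Y(sz),
\]
and
\begin{equation}\label{defF}
F(z,z')=\log\frac{\phi(z)-\phi(z')}{(z-z')(\phi(z)+\phi(z'))}=-T+\widetilde F(sz,sz').
\end{equation}
Statement (1) of Theorem \ref{main-3} is clear. The function $F$ is symmetric, and \eqref{eqY} becomes
\begin{equation}\label{meanfield}
F(\nu,z)=-T\phi(z).
\end{equation}

\subsection{A moment estimate}

For each $a\ge0$, the function $\langle\delta_1,J_\theta^a\delta_1\rangle$ has mean $\nu_a$ and is bounded by $R_0^a$ on $|\Im\theta|<2h$. Since $\beta(\alpha)=0$, Fourier series give a $1$-periodic solution, of mean zero, of
\[
b_a(\theta+\alpha)-b_a(\theta)=\langle\delta_1,J_\theta^a\delta_1\rangle-\nu_a .
\]
It is real for real $\theta$, and it is holomorphic and bounded by $CR_0^a$ on $|\Im\theta|<h$. Let $b(\theta)$ be the functional $(b_a(\theta))_a$. Note that $b_0=0$.

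Let $\theta$ be real, and let $J^\ell$ be the restriction of $J_\theta$ to $I_\ell=\{-\ell+1,\dots,\ell\}$. Denote its eigenvalues by $z_i$; they are simple. Let $\varphi_i$ be real normalized eigenvectors, and put $c_i=\varphi_i(-\ell+1)^2>0$.

For $|n|\le\ell$ let $S_n=\{j\in I_\ell:j\le n\}$. For a set $A$ of $\ell+n$ indices, define
\begin{equation}\label{vand}
p_n(A)=\det\big(\varphi_i(j)\big)_{i\in A,\,j\in S_n}^2=\prod_{i\in A}c_i\prod_{\substack{i,j\in A\\ i<j}}(z_i-z_j)^2 .
\end{equation}
The second equality holds because $\varphi_i(j)/\varphi_i(-\ell+1)$ is a monic polynomial in $z_i$ of degree $j+\ell-1$. By the Cauchy--Binet formula, $p_n$ is a probability distribution.

Let $\mu_A=\sum_{i\in A}\delta_{z_i}$, and let $\mu_n$ be the functional with
\[
(\mu_n)_a=\sum_{j\in S_n}\langle\delta_j,(J^\ell)^a\delta_j\rangle .
\]
For $|A|=\ell+n$ we put
\[
\xi_A=\mu_A-\mu_0+b(\theta),\qquad \xi_A'=\xi_A-n\nu .
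\]
Here $\mu_0$ means $\mu_n$ with $n=0$. Observe that $(\xi'_A)_0=0$.

\begin{lem}\label{mom}
There is $R\ge R_0$, depending only on $v$ and $\alpha$, with the following property. Let $\mathbf a=(a_1,\dots,a_m)$ with all $a_i\ge1$, let $|\mathbf a|=\sum a_i$, and let
\[
M_n^\ell(\mathbf a)=\sum_{|A|=\ell+n}p_n(A)\prod_{i=1}^m(\xi'_A)_{a_i}.
\]
Then $|M_n^\ell(\mathbf a)|\le\sqrt{m!}\,R^{|\mathbf a|}$. If $\ell>|n|+2|\mathbf a|+1$, then $M_n^\ell(\mathbf a)=M(\mathbf a;\theta+n\alpha)$. The function $M(\mathbf a;\cdot)$ is $1$-periodic and holomorphic on $|\Im\theta|<h$, and it satisfies the same bound there.
\end{lem}

\begin{proof}
Write $\xi'_A=(\mu_A-\mu_n)+b'$, where $b'=\mu_n-\mu_0-n\nu+b(\theta)$ does not depend on $A$.

The diagonal entries of $(J^\ell)^a$ and $J_\theta^a$ agree except at no more than $2a$ sites, all near the ends of $I_\ell$. By telescoping,
\[
|b'_a-b_a(\theta+n\alpha)|\le4aR_0^a,
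\]
and the difference is zero if $\ell>|n|+a$.

To treat $\mu_A-\mu_n$, we work in $\bigwedge^{\ell+n}\C^{I_\ell}$ with its basis $e_S=\bigwedge_{j\in S}\delta_j$. A matrix $B$ acts on this space as a derivation $d\Gamma(B)$. Put
\[
X_a=d\Gamma\big((J^\ell)^a\big)-(\mu_n)_a .
\]
The vector $\bigwedge_{i\in A}\varphi_i$ is an eigenvector of $X_a$ with eigenvalue $(\mu_A-\mu_n)_a$. Hence
\begin{equation}\label{fock}
\sum_Ap_n(A)\prod_i(\mu_A-\mu_n)_{a_i}=\langle e_{S_n},X_{a_1}\cdots X_{a_m}e_{S_n}\rangle .
\end{equation}
The right side is holomorphic in $\theta$. We estimate it for $|\Im\theta|<h$.

For a set $S$ with $|S|=|S_n|$, let
\[
\mathcal E(S)=\sum_{j\in S}j-\sum_{j\in S_n}j,\qquad \varrho=|S\setminus S_n| .
\]
Then $\mathcal E(S)\ge\varrho^2$. The matrix $(J^\ell)^a$ has bandwidth $a$, and its entries are bounded by $R_0^a$. So the coefficient of $e_S$ in $X_ae_S$ is at most $2\varrho R_0^a$ in modulus.

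Every other term of $X_ae_S$ moves one element $j\in S$ to a site $i\notin S$ with $|i-j|\le a$. Either $i$ or $j$ belongs to $S\triangle S_n$, or else $j\le n<i$. Thus there are at most $4a\varrho+a^2$ such terms, and each raises $\mathcal E$ by at most $a$. The coefficients of $X_ae_S$ therefore have $\ell^1$ norm at most $7a^2R_0^a\max(1,\mathcal E(S)^{1/2})$.

It follows that \eqref{fock} is bounded in modulus by $|\mathbf a|^{m/2}\prod_i7a_i^2R_0^{a_i}$. Moreover,
\[
|\mathbf a|^{m/2}\le m^{m/2}e^{|\mathbf a|/2}\le\sqrt{m!}\,e^{|\mathbf a|}.
\]
So \eqref{fock} is at most $\sqrt{m!}\,R_1^{|\mathbf a|}$ for a suitable $R_1$. We enlarge $R_1$ so that also $|b'_a|\le R_1^a$. Expanding the product that defines $M_n^\ell$ into $2^m$ terms gives the bound with $R=2R_1$.

Finally, only sites within distance $2|\mathbf a|+1$ of $n$ enter \eqref{fock}. When $I_\ell$ contains these sites, \eqref{fock} is a fixed polynomial in the values $v(\theta+n\alpha+j\alpha)$, $|j|\le2|\mathbf a|+1$. This proves the remaining statements.
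\end{proof}

\subsection{The infinite-volume limit}

Put
\[
\|g\|=\sum_{a\ge1}|g_a|R^a,\qquad \|F\|=\sum_{a,b\ge1}|F_{ab}|R^{a+b}.
\]
Let $\mathcal B$ be the Banach space of power series with norm $|g_0|+\|g\|$. Cauchy's estimates give $\|F\|=O(s^2)$ and $T\|\phi\|=O(s)$. We take $T$ so large that
\begin{equation}\label{small}
\|F\|\le\tfrac18,\qquad T\|\phi\|\le\tfrac18,\qquad T\nu(\phi)\ge1,\qquad \phi\le2\ \text{ on }[-R_0,R_0].
\end{equation}
For real $\theta$ and $g\in\mathcal B$, define
\[
\tau^\ell(\theta,g)=\sum_{|n|\le\ell}\ \sum_{|A|=\ell+n}p_n(A)\exp\big(F(\xi_A,\xi_A)+\xi_A(g)\big).
\]

\begin{prop}\label{limit}
There is a holomorphic function $\tau(\theta,g)$ on $\{|\Im\theta|<h\}\times\mathcal B$, $1$-periodic in $\theta$, with the following properties.

(1) For real $\theta$, $\tau^\ell(\theta,g)\to\tau(\theta,g)$ uniformly on bounded subsets of $\mathcal B$.

(2) $\tau(\theta,g)>0$ if $\theta$ and the coefficients of $g$ are real.

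(3) $\tau(\theta+\alpha,g-2T\phi)=e^{T\nu(\phi)-\nu(g)}\,\tau(\theta,g)$.
\end{prop}

\begin{proof}
Substitute $\xi_A=n\nu+\xi'_A$ and use \eqref{meanfield}. This gives
\begin{equation}\label{series}
\tau^\ell(\theta,g)=\sum_{|n|\le\ell}e^{-n^2T\nu(\phi)+n\nu(g)}\,Z_n^\ell(g-2nT\phi),
\end{equation}
where
\[
Z_n^\ell(g)=\sum_Ap_n(A)\exp\big(F(\xi'_A,\xi'_A)+\xi'_A(g)\big).
\]
Since $(\xi_A')_0=0$, expanding the exponential yields
\begin{equation}\label{Z}
Z_n^\ell(g)=\sum_{j,l\ge0}\frac1{j!\,l!}\sum_{\mathbf a}F_{a_1a_2}\cdots F_{a_{2j-1}a_{2j}}\,g_{a_{2j+1}}\cdots g_{a_{2j+l}}\,M_n^\ell(\mathbf a),
\end{equation}
where $\mathbf a$ runs over $(2j+l)$-tuples of positive integers. Define $Z(\theta,g)$ by the same series, with $M(\mathbf a;\theta)$ in place of $M_n^\ell(\mathbf a)$.

We have $(2j+l)!\le2^{4j+l}(j!)^2l!$. By Lemma \ref{mom}, both series are majorized term by term by one series, whose sum is at most
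\[
\sum_j(4\|F\|)^j\sum_l\frac{(\sqrt2\,\|g\|)^l}{\sqrt{l!}}\le3e^{2\|g\|^2}.
\]
The last step uses the Cauchy--Schwarz inequality. Hence $Z$ is holomorphic, and $Z_n^\ell(g)\to Z(\theta+n\alpha,g)$ uniformly on bounded sets. Put
\begin{equation}\label{theta}
\tau(\theta,g)=\sum_{n\in\Z}e^{-n^2T\nu(\phi)+n\nu(g)}\,Z(\theta+n\alpha,g-2nT\phi).
\end{equation}
By \eqref{small}, the $n$th terms of \eqref{series} and \eqref{theta} are bounded by
\[
3\exp\big(-\tfrac34n^2+|n||\nu(g)|+4\|g\|^2\big).
\]
This proves holomorphy and (1).

For real data, Jensen's inequality and Lemma \ref{mom} give $Z_n^\ell(g)\ge\exp(-\sqrt2\|F\|-\|g\|)$. So every term of \eqref{theta} is positive, which proves (2). Statement (3) follows by shifting $n$ in \eqref{theta}.
\end{proof}

\subsection{Proof of Theorem \ref{main-3}}

Let $g_{x,t}=-2x\phi+8t\phi^3$, and define
\[
u_\theta(x,t)=-2\partial_x^2\log\tau(\theta,g_{x,t}).
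\]
By Proposition \ref{limit}, this function is real-analytic in $(\theta,x,t)\in\T\times\R^2$. Since $\nu(g_{x,t})$ is linear in $x$, statement (3) of that proposition gives
\[
u_{\theta+\alpha}(x+T,t)=u_\theta(x,t).
\]
Hence $U(\theta_1,\theta_2,t):=u_{\theta_2+\alpha\theta_1}(T\theta_1,t)$ is real-analytic on $\T^2\times\R$, and \eqref{hull} holds.

Now apply Lemma \ref{sol} with
\[
k_i=\phi(z_i),\qquad \rho_i=c_i\exp\big(F(z_i,z_i)-2F(\mu_0-b(\theta),z_i)\big).
\]
By \eqref{defF},
\[
\prod_{\substack{i,j\in A\\ i<j}}\Big(\frac{k_i-k_j}{k_i+k_j}\Big)^2=\prod_{\substack{i,j\in A\\ i<j}}(z_i-z_j)^2\cdot\exp\Big(F(\mu_A,\mu_A)-\sum_{i\in A}F(z_i,z_i)\Big).
\]
Use \eqref{vand} and complete the square. With $\mu'=\mu_0-b(\theta)$, the tau function \eqref{tau} becomes
\[
e^{-F(\mu',\mu')+\mu'(g_{x,t})}\,\tau^\ell(\theta,g_{x,t}).
\]
The first factor is the exponential of an affine function of $(x,t)$. So $u_\theta$ is a limit of multisoliton solutions, and the convergence is locally uniform with all derivatives. Therefore $u_\theta$ solves \eqref{kdv}, and $u_\theta(\cdot,t)\in\mathcal R$ for every $t$. Lemma \ref{mar} and the equation give the bounds in statement (2).

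It remains to find the spectrum. For large real $k$, the function $f_k=\log\frac{k-\phi}{k+\phi}$ belongs to $\mathcal B$. Passing from $\tau$ to $\tau^{(k)}$ in Lemma \ref{sol} amounts to adding $f_k$ to $g_{x,t}$. In the limit,
\[
\psi_\theta(x)=e^{-kx}\,\frac{\tau(\theta,g_{x,t}+f_k)}{\tau(\theta,g_{x,t})}
\]
is a positive solution of $H_{u_\theta(\cdot,t)}\psi=-k^2\psi$. By Proposition \ref{limit}(3),
\[
\psi_{\theta+\alpha}(x+T)=e^{-kT-\nu(f_k)}\psi_\theta(x).
\]
For large $k$ this solution decays exponentially at $+\infty$. So it is $\psi_+$, and the function $w$ of Lemma \ref{jm} is
\begin{equation}\label{w}
w=k+\frac1T\int\log\frac{k-\phi(z)}{k+\phi(z)}\,d\nu(z).
\end{equation}
By analytic continuation, \eqref{w} holds for all nonreal $E$.

The upper half-plane in $E$ corresponds to $\Im k<0$. Taking boundary values, we find that the integrated density of states equals
\[
\frac1T\,\nu\{\phi>k\}\quad\text{at }E=-k^2<0,
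\]
and
\[
\frac\varkappa\pi+\frac1T-\frac2{\pi T}\int\arctan\frac\varkappa\phi\,d\nu\quad\text{at }E=\varkappa^2,\ \varkappa\ge0 .
\]
For large $T$ the second expression is strictly increasing in $\varkappa$. Lemma \ref{jm} now gives statement (3).
\hfill$\Box$

\section{The time frequencies of the critical gas}\label{s5}

From now on $v=2\cos2\pi\theta$. Then $\Sigma\subset[-4,4]$ has no isolated points and has Lebesgue measure zero \cite{La,AK}.

For a measure $\mu$, write $P^\mu(z)=\int\log|z-y|\,d\mu(y)$. By the Thouless formula, $L=P^\nu$ is the Lyapunov exponent of $J_\theta$. It is positive off $\Sigma$, and it vanishes on $\Sigma$ \cite{BJ}. Being nonnegative and upper semicontinuous, it is continuous on $\C$. So $L$ is the Green function of $\widehat\C\setminus\Sigma$, and this domain is regular for the Dirichlet problem.

Call a signed measure $\zeta$ \emph{dominated} if $|\zeta|\le C\nu$ for some $C$. Dominated measures have finite logarithmic energy. We will use the following observation twice.

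\begin{lem}\label{dom}
Let $p$ be a real function near $\Sigma$ that is harmonic off $\Sigma$ and satisfies $|p|\le CL$. Then $\frac1{2\pi}\Delta p$ is a signed measure with $|\frac1{2\pi}\Delta p|\le C\nu$.
\end{lem}

\begin{proof}
The functions $CL\pm p$ are continuous and nonnegative, vanish on $\Sigma$, and are harmonic elsewhere. Hence they are subharmonic.
\end{proof}

\begin{lem}\label{D}
Let $f$ be holomorphic near $\Sigma$ and real on the real axis. There is a unique dominated measure $Df$ of total mass zero such that $f+P^{Df}$ is constant on $\Sigma$. Moreover,
\[
|D(z^n)|\le C5^n\nu,\qquad \int f\,d(Dg)=\int g\,d(Df).
\]
\end{lem}

\begin{proof}
Let $\tilde f$ be the solution of the Dirichlet problem in $\widehat\C\setminus\Sigma$ with boundary values $f$. Take a small bounded neighborhood $O$ of $\Sigma$. The maximum principle gives $|\Re f-\tilde f|\le CL$ in $O$, with $C=2\sup_O|f|/\min_{\partial O}L$.

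By Lemma \ref{dom}, $Df:=-\frac1{2\pi}\Delta\tilde f$ is dominated. Since $\tilde f$ is bounded, $Df$ has mass zero and $\tilde f+P^{Df}$ is constant. For $f=z^n$ we take $O=\{|z|<5\}$.

The difference of two solutions has mass zero and energy zero, so it vanishes \cite[Lemma I.1.8]{ST}. Both sides of the last identity equal $-\iint\log|x-y|\,d(Df)(x)\,d(Dg)(y)$.
\end{proof}

\begin{prop}\label{indep}
There are $T_1$ and a countable set $\mathcal T$ with the following property. Let $T>T_1$ and $T\notin\mathcal T$, and let $\zeta$ be a dominated measure such that
\begin{equation}\label{disp}
\phi(z)^3+\int\log\Big|\frac{\phi(z)-\phi(y)}{\phi(z)+\phi(y)}\Big|\,d\zeta(y)=0\qquad(z\in\Sigma).
\end{equation}
Choose a point $y_j$ in each bounded gap of $\Sigma$. Then the numbers $\zeta((y_j,\infty))$ are linearly independent over $\Z$.
\end{prop}

\begin{proof}
We first show that \eqref{disp} determines $\zeta$. Write $\zeta=c\nu+\zeta_0$, where $\zeta_0$ has mass zero. Use \eqref{defF}, \eqref{meanfield} and the vanishing of $P^\nu$ on $\Sigma$. Then \eqref{disp} reads
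\[
g+P^{\zeta_0}=0\ \text{ on }\Sigma,\qquad g:=\phi^3-cT\phi+F(\zeta_0,\cdot).
\]
Hence $\zeta_0=Dg$, and $\nu(g)=-\int L\,d\zeta_0=0$.

Put $Q(y)=Tg(y/s)=\sum Q_ny^n\in\mathcal A$, and write $cT=1+\eps\lambda$. Then
\begin{equation}\label{zeta}
T\zeta=(1+\eps\lambda)\nu+D_sQ,\qquad D_sQ:=\sum_{n\ge1}Q_ns^nD(z^n).
\end{equation}
The pair $(Q,\lambda)\in\mathcal A\times\C$ solves the linear system
\begin{equation}\label{lin}
\begin{gathered}
Q+\lambda(1+\eps Y)-\int\widetilde F(\cdot,sz)\,d(D_sQ)(z)=2Y+3\eps Y^2+\eps^2Y^3,\\
\int Q(sz)\,d\nu(z)=0 .
\end{gathered}
\end{equation}
By Lemmas \ref{phi} and \ref{D}, this system depends holomorphically on $(s,\eps)$ near $(0,0)$, in operator norm. At $(0,0)$ it reads $Q+\lambda=2W$, $Q(0)=0$. The operator there is invertible, and the solution is $(2W,0)$.

So there is $T_1$ such that \eqref{lin} has a unique solution for every $T>T_1$. This solution is real-analytic in $T$ and tends to $(2W,0)$ as $T\to\infty$. Let $\zeta_T$ be the measure it defines through \eqref{zeta}. We have shown that $\zeta=\zeta_T$.

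Now let $f=\sum n_j\mathbf 1_{(y_j,\infty)}$ be a finite sum with integer coefficients, not all zero. Then $f$ extends to a locally constant function near $\Sigma$, and it does not vanish identically on $\Sigma$. The function $T\zeta_T(f)$ is real-analytic on $(T_1,\infty)$. We claim that it is not identically zero.

If $\nu(f)\ne0$, it tends to $\nu(f)$ as $T\to\infty$. Suppose instead that $\nu(f)=0$. Then $f$ is not constant on $\Sigma$, so $Df\ne0$. Hence there is a smallest $n\ge1$ for which
\[
d_n:=\int f\,dD(z^n)=\int z^n\,d(Df)\ne0 .
\]
We have $|d_m|\le C_f5^m$, and $|Q_m|\le Cr^{-m}$ uniformly for large $T$. Therefore
\[
s^{-n}\,T\zeta_T(f)=\sum_{m\ge n}Q_ms^{m-n}d_m\longrightarrow2W_nd_n\qquad(T\to\infty).
\]
The limit is nonzero by \eqref{lambert}, which proves the claim.

Thus $T\mapsto\zeta_T(f)$ has countably many zeros. There are countably many functions $f$, and we let $\mathcal T$ be the union of their zero sets.
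\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

We need one fact about almost periodic functions.

\begin{lem}\label{kron}
Let $\omega\in\R^N$ have rationally independent components, and let $p:\R\to\R^N$ be almost periodic. Then $0$ belongs to the closure of $\{\omega t+p(t):t\in\R\}$ in $\T^N$.
\end{lem}

\begin{proof}
By uniform approximation we may assume that $p$ is a trigonometric polynomial. Then $p(t)=\tilde p(t\lambda)$ and $\omega=B\lambda$, where $\lambda\in\R^M$ has rationally independent components, $\tilde p$ is continuous on $\T^M$, and $B$ is an integer matrix. Since the components of $\omega$ are independent, $B$ has rank $N$. Let $B^+$ be a real right inverse of $B$.

By Brouwer's theorem, $y+\tilde p(B^+y)=0$ has a solution $y\in\R^N$. By Kronecker's theorem, $t\lambda$ comes arbitrarily close to $B^+y$ modulo $\Z^M$. At such times $\omega t+p(t)$ is close to $0$ in $\T^N$.
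\end{proof}

Take $T$ large and outside $\mathcal T$. Let $u=u_\theta$ be the solution from Theorem \ref{main-3} for the critical almost Mathieu operator, and write $\mathcal S=\Sigma^T\cup[0,\infty)$. Statement (1) of Theorem \ref{main} is already proved. Suppose that statement (2) fails.

\subsection{The hull}

By Lemma \ref{mar}, the map $x\mapsto u(x,\cdot)$ is holomorphic from the strip $|\Im x|<1/4$ into $C_b(\R)$. The almost periodic functions form a closed subspace of $C_b(\R)$. By the identity theorem in the quotient space, $u(x,\cdot)$ is almost periodic for every $x$. By continuity, this holds uniformly for $x$ in compact sets.

Let $\mathcal G$ be the closure of the set of time translates of $u$, for convergence that is uniform in $t$ and locally uniform in $x$. Then $\mathcal G$ is compact, and time translation on it is minimal. Every continuous function on $\mathcal G$ is almost periodic along the orbit of $u$. Every $\tilde u\in\mathcal G$ solves \eqref{kdv} and takes values in $\mathcal R$.

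We claim that
\begin{equation}\label{iso}
\Sp(H_{\tilde u(\cdot,t)})=\mathcal S\qquad(\tilde u\in\mathcal G,\ t\in\R).
\end{equation}
The left side does not depend on $t$, by Section \ref{s3}. It is contained in $\mathcal S$, because the spectrum cannot grow under strong resolvent limits. The reverse inclusion follows in the same way, since $u$ is a limit of time translates of $\tilde u$.

By \eqref{iso}, for $E\notin\mathcal S$ the resolvents of the operators $H_{\tilde u(\cdot,0)}$ are uniformly bounded and depend strongly continuously on $\tilde u$. Consequently the Green function $G(E)$ and the direction of $(\psi_+(0),\psi_+'(0))$ are jointly continuous on $\mathcal G\times(\C\setminus\mathcal S)$. Both are holomorphic in $E$.

\subsection{Identification of the frequencies}

For $E\notin\mathcal S$, let $\psi$ solve \eqref{lax} with $\psi(\cdot,0)=\psi_+$. Suppose that $\Im E>0$, or that $E$ is close to a real point outside $\mathcal S$. Then $|\psi_x+i\psi|$ is comparable to $|\Psi|$ at $x=0$, uniformly in $t$.

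The quantity $\partial_t\log(\psi_x+i\psi)(0,t)$ is therefore a continuous function on $\mathcal G$, evaluated along the orbit of $u$. Let $4\Lambda$ be its mean value. Then $\Lambda$ is holomorphic in $E$, and
\[
\Re\Lambda=\lim_{t\to\pm\infty}\frac{\log|\Psi(0,t)|}{4t}.
\]
Extend $\Re\Lambda$ to $\Im E<0$ by symmetry, and denote the result, as a function of $k$, by $\mathfrak h$. It is harmonic in $\{\Re k>0\}\setminus\phi(\Sigma)$. Lemma \ref{speed} gives $|\mathfrak h|\le C\gamma$ on bounded sets, where $\gamma=\Re w$.

By \eqref{w}, $\gamma$ extends continuously by zero to the imaginary axis. By \eqref{w}, \eqref{defF} and \eqref{meanfield},
\[
\gamma\big|_{k=\phi(z)}=L(z)/T\qquad\text{for $z$ near }\Sigma .
\]
Hence $\mathfrak h$ extends continuously by zero to the imaginary axis and to $\phi(\Sigma)$. By Lemma \ref{dom}, the measure $\zeta=\frac1{2\pi}\Delta(\mathfrak h\circ\phi)$ is dominated.

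For $\Im E>0$, the function $\log(m_++i)$ is bounded in time. So by \eqref{lax}, $4\Lambda$ is also the mean value of $(2u-4k^2)m_+-u_x$ at $x=0$. Lemma \ref{mar} gives
\[
m_+=-k-\frac u{2k}+\frac{\sigma_1}{k^2}+O(k^{-3}),
\]
with $\sigma_1$ real and bounded. Therefore $\Lambda=k^3+c_0+O(1/k)$ as $k\to\infty$, with $c_0$ real.

Consider the difference between $\mathfrak h$ and the real part of the right side of
\begin{equation}\label{Lambda}
\Lambda=k^3+\int\log\frac{k-\phi(y)}{k+\phi(y)}\,d\zeta(y).
\end{equation}
This difference is harmonic in $\Re k>0$, vanishes on the imaginary axis, and tends to $c_0$ at infinity. So $c_0=0$ and the difference is zero. The expansion at infinity then fixes the imaginary constant, and \eqref{Lambda} holds for $\Im E>0$. Since $\mathfrak h=0$ on $\phi(\Sigma)$, the measure $\zeta$ satisfies \eqref{disp}.

Now let $E_j=-\phi(y_j)^2$ be any point of the $j$th bounded gap of $\Sigma^T$. Take $\psi$ real at this energy, and let $\vartheta_j(t)$ be a continuous argument of $(\psi_x+i\psi)(0,t)$. The function $e^{2i\vartheta_j}$ is almost periodic. By Bohr's theorem on the argument of an almost periodic function \cite{JT},
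\[
\vartheta_j(t)/\pi=\omega_jt+p_j(t),\qquad p_j\text{ almost periodic}.
\]
Taking the imaginary part of \eqref{Lambda} at $E_j$, we obtain
\[
\omega_j=\frac4\pi\Im\Lambda=-4\,\zeta((y_j,\infty)).
\]
By Proposition \ref{indep}, the numbers $\omega_j$ are rationally independent.

\subsection{The contradiction}

Fix $N$. For each $j\le N$, choose $E_j$ within $1/N$ of the right end of the $j$th gap. By Lemma \ref{kron} and the compactness of $\mathcal G$, there is $u_N\in\mathcal G$ whose Weyl solutions $\psi_+$ at the energies $E_1,\dots,E_N$ all vanish at $x=0$, $t=0$. The Green function of $u_N(\cdot,0)$ then vanishes at each $E_j$. It is increasing in every gap, so it is negative on the part of the $j$th gap to the left of $E_j$.

Let $u_*\in\mathcal G$ be a limit point of the sequence $u_N$. The Green function $G$ of $u_*(\cdot,0)$ satisfies $G\le0$ on every bounded gap of $\Sigma^T$. Since it is strictly increasing there, $G<0$ on these gaps.

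Let $I=(\min\Sigma^T,\max\Sigma^T)$. Because $\Sigma^T$ has measure zero, $\arg G(E+i0)=\pi$ for almost every $E\in I$. The function $\arg G$ is bounded and harmonic in the upper half-plane, so it is the Poisson integral of its boundary values. By the reflection principle, $\log G-i\pi$ continues analytically across $I$ and is real on $I$.

It follows that $m_++m_-=-1/G$ is analytic and real on $I$. Both $m_+$ and $m_-$ are Herglotz functions, so neither of their measures charges $I$. Thus the two half-line Dirichlet operators have no spectrum in $I$, and $H_{u_*(\cdot,0)}$ has no essential spectrum in $I$.

By \eqref{iso}, however, its spectrum contains $\Sigma^T\cap I$, which is nonempty and has no isolated points. This contradiction proves Theorem \ref{main}.
\hfill$\Box$

\end{document}
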